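# Ergodicity and dense orbits in generic outer billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the outer billiard around a Baire generic convex body is ergodic for the area on the whole exterior of the body. The same holds for a generic body with $C^{1,1}$ boundary and a prescribed upper bound on the curvature. For these tables almost every orbit is dense, so bounded orbits and escaping orbits both have zero measure.

**Keywords:** outer billiard, Moser–Neumann problem, ergodicity, oscillatory orbit

## 1. Introduction and background

Let $K$ be a strictly convex body in the plane. Each exterior point $z$ lies on two supporting lines of $K$. The outer billiard map $F$ selects one of them by a fixed orientation and reflects $z$ in its contact point. It is an area preserving homeomorphism of $\mathbb R^2\setminus K$.

Moser [11] proposed this map as a model for the stability problem of celestial mechanics, and asked whether its orbits are bounded. They are when the boundary is sufficiently smooth and positively curved (Moser, Douady [3]), and also for quasi-rational polygons [8]. Unbounded orbits were found by Schwartz [13] for irrational kites, and by Dolgopyat and Fayad [2] for the semi-disc. Li [10] showed that the semi-disc is only partly unstable: elliptic islands fill a positive proportion of the plane.

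Among strictly convex tables, Boyland [1] constructed examples with orbits converging to the boundary. Sorrentino [14] recently proved that a generic centrally symmetric $C^1$ table has an escaping orbit. His argument is topological and does not describe typical orbits. Genin [4] found tables that are hyperbolic on a bounded invariant region. To our knowledge, no planar table was known with a dense orbit, or with almost every orbit unbounded.

In this paper we show that, for a generic table, stability fails completely: the map is ergodic on its entire phase space (Theorem 1). The result holds even under a uniform upper bound on the curvature.

The Baire category scheme goes back to Oxtoby and Ulam [12]. For inner billiards, Gruber [7] obtained dense trajectories in generic convex tables. Generic ergodicity of conservative $C^1$ diffeomorphisms was recently proved in [5] by random perturbations at several scales, and we also use such perturbations. Our setting has two further difficulties. The area is infinite, and a change of the table moves an entire tangent ray, so no perturbation is local in phase space.

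We turn the second difficulty into a tool. We insert many short, almost flat sides in the table, and each of them links the points along its tangent line. Random oscillations of the curvature connect typical points to this network of lines.

**Plan of the paper.** The results are stated in Section 3. In Section 4 we reduce them to an approximation statement, Proposition A. We deduce it from an estimate on close returns (Proposition B) and an inequality of Poincaré type (Proposition C). Section 5 proves Proposition C, and Section 6 lists open questions. The proof of Proposition B is in the Appendix.

## 2. Notations

Put $\mathbf n(\theta)=(\cos\theta,\sin\theta)$ and $\mathbf e=\mathbf n'$. An *oval* is a body whose support function $h$ is $C^\infty$ and whose radius of curvature $\rho=h+h''$ is positive. We identify an oval with $h$. Its boundary is $\gamma=h\mathbf n+h'\mathbf e$. Each exterior point has unique coordinates $\theta=\theta(z)$ and $L=L(z)>0$ with

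$$z=\gamma(\theta)-L\mathbf e(\theta),\qquad Fz=\gamma(\theta)+L\mathbf e(\theta).$$

The area element is $L\,d\theta\,dL$, and

$$d\theta=\frac{\langle dz,\mathbf n\rangle}{L},\qquad DF(z)v=-v+\frac{2\rho}{L}\langle v,\mathbf n\rangle\mathbf e.\tag{2.1}$$

The other tangent line through $z$ has angle $\theta^-(z)=\theta(F^{-1}z)$. A reflection of the plane conjugates $F^{-1}$ to the map of the reflected table and exchanges the two angles. Every statement therefore has a *mirror version*. We extend $F$ by the identity on the table.

Distances between angles are taken in $\mathbb R/2\pi\mathbb Z$. The letters $C,c$ denote positive constants that may change from line to line. For $N\ge2$ we put

$$\mathcal A_Nf=(1-\zeta)\sum_{k\ge0}\zeta^k f\circ F^k,\qquad \zeta=1-1/N.$$

## 3. Main results

For $R\ge0$, let $\mathcal K_R$ be the set of convex bodies that are the sum of a compact convex set and a disc of radius $R$. With the Hausdorff metric it is a Baire space. The space $\mathcal K_0$ contains all convex bodies. For $R>0$, the members of $\mathcal K_R$ are the bodies with $C^{1,1}$ boundary and curvature at most $1/R$.

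**Theorem 1 (Generic ergodicity).** *For every $R\ge0$ there is a residual set of strictly convex bodies $K\in\mathcal K_R$ whose outer billiard map is ergodic. That is, every invariant measurable subset of $\mathbb R^2\setminus K$ has zero area or a complement of zero area.*

**Theorem 2 (Typical orbits).** *For these tables, the forward orbit of almost every point is dense in $\mathbb R^2\setminus K$. In particular, it is unbounded and accumulates at every point of $\partial K$. The bounded orbits and the escaping orbits have zero measure.*

**Remark.** These tables have no elliptic island and no invariant Jordan curve in their exterior. They occur arbitrarily close to the disc, whose outer billiard is integrable.

## 4. Proof of Theorems 1 and 2

**Proposition A.** *Let $K_0$ be an oval with $\rho>R$. Let $D_1,D_2$ be closed discs of equal radius disjoint from $K_0$, and let $f=1_{D_1}-1_{D_2}$. For every $\eta>0$ there are an integer $N$ and an oval with $\rho>R$, within distance $\eta$ of $K_0$, for which $\|\mathcal A_Nf\|_1<\eta$.*

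*Proof of Theorem 1.* Ovals with $\rho>R$ are dense in $\mathcal K_R$. Hence the strictly convex bodies form a dense $G_\delta$ subset, and we work in it. There $F$ and $F^{-1}$ depend continuously on $K$, locally uniformly on the exterior.

Let $D_1,D_2$ have rational centres and equal rational radii, and let $m\ge1$. Among the bodies disjoint from $D_1\cup D_2$, the condition "$\|\mathcal A_Nf\|_1<1/m$ for some $N$" is open. It is dense by Proposition A. So a generic $K$ satisfies $\inf_N\|\mathcal A_Nf\|_1=0$ for all such pairs of discs in its exterior.

If $E$ is invariant, then $\int_Ef=\int_E\mathcal A_Nf$. Thus $|E\cap D_1|=|E\cap D_2|$ for all these pairs. By the Lebesgue density theorem, $E$ is null or conull. ∎

*Proof of Theorem 2.* A wandering set of positive area could be cut into two parts generating disjoint invariant sets. So $F$ is conservative. The points that visit a given exterior disc infinitely often then form an invariant set of positive area, which is conull. Apply this to all rational discs. ∎

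It remains to prove Proposition A. We fix $K_0$, with support function $h_0$ and with the origin in its interior, and we fix $D_1,D_2$.

### 4.1 Random tables

Fix a smooth even function $\chi$, supported in $(-1,1)$ and equal to $1$ on $[-2/3,2/3]$. A *scale* is a number $\varepsilon=2\pi2^{-j}$. A *cell* of scale $\varepsilon$ is an interval $(\theta_*-\varepsilon,\theta_*+\varepsilon)$ with $\theta_*\in\varepsilon\mathbb Z$. A *level* of scale $\varepsilon$ and strength $\kappa\le1$ is the sum, over these cells, of the functions

$$\kappa\varepsilon^2\chi(x)(a_0+a_1x+a_2x^2),\qquad x=(\theta-\theta_*)/\varepsilon.$$

The vectors $a=(a_0,a_1,a_2)$ are independent and lie in the unit ball. The *core* of a cell is the set $|x|\le2/3$. A level has $C^2$ norm at most $C\kappa$. Distinct levels are always independent.

Given a reference oval $K_*$ and a large number $B$, put

$$\Omega_B=\{z:\operatorname{dist}(z,K_*)\ge1/B,\ |z|\le B\}.$$

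In this subsection and the next, all tables are ovals within $C^1$ distance $B^{-C_0}$ of $K_*$, and all scales are at most $B^{-C_0}$. Here $C_0$ is a large constant. The constants depend only on the radii of two circles about the origin between which $\partial K_*$ lies. On $\Omega_B$ we have

$$c/B\le L\le CB,\qquad c/B\le\theta-\theta^-\le\pi-c/B,\tag{4.1}$$

even if $\theta$ and $\theta^-$ are computed for two different tables.

**Lemma 1.** *Fix $z\in\Omega_B$ and all coefficients except those of one cell. Then $\theta(z)$ and $\theta^-(z)$ vary by at most $CB\kappa\varepsilon^2$. Where $\theta(z)$ lies in the core, $(\theta,L,a_2)$ are coordinates on the space of coefficients, and*

$$da_0\,da_1\,da_2=L\kappa^{-2}\varepsilon^{-3}\,d\theta\,dL\,da_2.$$

*Proof.* The coordinates of $z$ solve

$$h(\theta)-\langle z,\mathbf n(\theta)\rangle=0,\qquad h'(\theta)-\langle z,\mathbf e(\theta)\rangle-L=0.\tag{4.2}$$

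The $\theta$-derivative of the first expression is $L$. This gives the bound for $\theta$, and by symmetry for $\theta^-$. In the core, (4.2) determines $(a_0,a_1)$ from $(\theta,L,a_2)$. The Jacobian of (4.2) has modulus $L$ in $(\theta,L)$, and modulus $\kappa^2\varepsilon^3$ in $(a_0,a_1)$. ∎

Freeze all levels but one, of scale $\varepsilon$. The *resampled process* uses an independent copy of this level at each reflection.

**Lemma 2.** *The true and resampled orbits of a given point can be coupled so that they agree, together with their angles and derivatives, whenever the true orbit segment stays in $\Omega_B$ and its angles are pairwise more than $10\varepsilon$ apart.*

*Proof.* Let $\theta^\circ(z)$ be the angle of $z$ for the table without this level. By Lemma 1, the reflection at $z$ involves only the three cells nearest to $\theta^\circ(z)$. Reveal the cells as the orbit uses them. Under the stated condition no cell is used twice. ∎

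### 4.2 Close returns of the tangent line

Let $p$ be a sum of levels containing every scale in $[r,r_0]$, where $r_0$ is a scale. Suppose these levels have strengths at least $\kappa$ and coefficient densities at most $\Delta$, with $\Delta\ge1$.

Let $h,h^1,\dots,h^\nu$ be support functions and $W$ a closed set of angles. Assume that near each angle outside $W$, the function $h$ coincides with some $h^i$. Assume also that every $h^i+p$ is *tame*, meaning that its boundary satisfies

$$|\gamma(\theta)-\gamma(\theta')|\le B(|\theta-\theta'|+r).$$

A *path of length $m$* is an orbit segment $z_1,\dots,z_m\in\Omega_B$ of $h+p$, with angles $\theta_0=\theta^-(z_1)$ and $\theta_k=\theta(z_k)$, such that $\theta_1,\dots,\theta_{m-1}\notin W$. We measure sets of paths by $\mathfrak m$, the product of the law of $p$ and the area in $z_1$.

**Proposition B.** *Let $m\le n$, where $n\ge2$ and $\log n\le B$. Put*

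$$Z=\frac{n\nu B\Delta\log(1/r)}{\kappa r_0},\qquad\Lambda=Z^{C\log n}.$$

*(a) The paths having two angles within $r$ of each other have measure at most $\Lambda r$.*

*(b) Let $I$ be an interval of length at most $r$, and $\Theta$ a set of at most $\nu$ angles. The paths with $\theta_0\in I$ and with $\theta_m$ within $r$ of $\Theta\cup\{\theta_0,\dots,\theta_{m-1}\}$ have measure at most $\Lambda r^{1+1/(C\log n)}$.*

### 4.3 The construction

Let $\delta\to0$ with $2\pi/\delta$ an integer, and put $\ell=\log(1/\delta)$. From now on constants may depend on $K_0,D_1,D_2$. The sign $\approx$ means that we choose a scale within a factor $2$ of the given number. Set

$$r_0\approx e^{-(\log\ell)^2},\qquad\varepsilon_1\approx\delta^{1/2},\qquad\varepsilon_2\approx e^{-\ell^2},$$

$$\sigma=\delta^2,\qquad w=\delta^{50}\varepsilon_2,\qquad\tau=\lceil\ell^{200}\rceil,\qquad\lambda=e^{-\ell^{30}}.$$

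*The sides.* Put $\vartheta_i=i\delta$, $\Theta=\{\vartheta_i\}$, $W_i=[\vartheta_i,\vartheta_i+w]$ and $W=\bigcup W_i$. Let $\varphi$ be smooth, supported in $[-1/2,1/2]$, with $\varphi(x)=x$ near $0$. Define

$$\tilde g(\theta)=\sigma\delta\,\varphi\big((\theta-w/2)/\delta\big).$$

Let $g$ be the smooth function that vanishes for $\theta\le0$, equals $\tilde g$ for $\theta\ge w$, and is a convex mollification of $\sigma(\theta-w/2)_+$ on $[0,w]$. Put

$$h=h_0+\sum_i g(\cdot-\vartheta_i),\qquad h^i=h_0+\tilde g(\cdot-\vartheta_i).$$

Then $h=h^i$ on the whole gap between $W_i$ and $W_{i+1}$, and the $h^i$ are bounded in $C^3$. Moreover $h+h''\ge h_0+h_0''-C\delta$. The boundary arc over $W_i$ is almost flat and has length $\sigma+O(w)$.

*The noise.* Let $p$ be the sum of levels at all scales in $[\varepsilon_2,r_0]$. The strength is $\ell^{-1}$ at the scale $\varepsilon_1$ and $\ell^{-80}$ at the other scales. The coefficients have density proportional to $e^{-\ell^2|a|^2}$ on the unit ball.

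We have $\|p\|_{C^2}=o(1)$. Thus, for every smooth $q$ with $\|q\|_{C^2}\le\varepsilon_2$, the table $h+p+q$ is an oval with $\rho>R$, at $C^1$ distance $O(r_0)$ from $K_0$.

**Lemma 3.** *For these tables, forward and backward orbits starting in a fixed compact subset of $\mathbb R^2\setminus K_0$ stay in another fixed compact subset for $3\tau$ steps. The same holds for resampled orbits.*

*Proof.* By the theorem of Moser and Douady [3, 11], the map $F_0$ of $K_0$ has smooth invariant circles around $K_0$, arbitrarily close to $K_0$ and to infinity, on which it is smoothly conjugate to a rotation. Choose two that enclose the given compact set between them.

Since $F_0$ preserves area, near each circle there is a transverse coordinate $y$, vanishing on the circle, with $y\circ F_0=y+O(y^2)$. Our maps differ from $F_0$ by $O(r_0)$ on compact sets, and $\tau^2r_0\to0$. By induction, in $3\tau$ steps an orbit passes at most $O(\tau r_0)$ beyond either circle. ∎

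**Proposition C.** *There is a compact set $\Omega\subset\mathbb R^2\setminus K_0$, containing $D_1\cup D_2$, with the following property. Let $\|q\|_{C^2}\le\varepsilon_2$ and let $T$ be the map of $h+p+q$. There is a function $\tilde f$, depending measurably on $p$ and $q$, such that $|\tilde f|\le1_{D_1\cup D_2}$ and $\mathbb E_p\|f-\tilde f\|_1=o(1)$ uniformly in $q$. For every Lipschitz function $\psi$ it satisfies*

$$\Big|\int\tilde f\psi\Big|\le w^{-5}\Big(\max_{m\le2\tau+2}\int_{\Omega\cap T^{-m}\Omega}|\psi\circ T^m-\psi|+\lambda\sup_\Omega|\nabla\psi|\Big).$$

### 4.4 Slow growth at infinity

To handle the infinite area we use the adiabatic invariant that also appears in [2, 10].

**Lemma 4.** *Consider an oval near $K_0$ whose support function has $C^3$ norm at most $M$, where $M$ is large. Let $b(\theta)$ be its width in the direction $\mathbf n(\theta)$, and put $H=L\,b(\theta)$. For $L\ge M^C$,*

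$$|H(F^2z)-H(z)|\le M^CL^{-2}.$$

*Proof.* Let $(\theta',L')$ be the coordinates of $Fz$, with $\theta'=\theta+\pi-t$. Project the identity $\gamma(\theta)+L\mathbf e(\theta)=\gamma(\theta')-L'\mathbf e(\theta')$ on $\mathbf n(\theta)$ and on $\mathbf n(\theta')$. This gives

$$L'\sin t=b(\theta)-\tfrac12\rho(\theta+\pi)t^2+O(Mt^3),\qquad L\sin t=b(\theta')-\tfrac12\rho(\theta)t^2+O(Mt^3).$$

Hence

$$H(Fz)-H(z)=\frac{(\rho(\theta)-\rho(\theta+\pi))\,b(\theta)^2}{2L}+O(M^CL^{-2}).$$

At the next step the main term changes sign, up to the same error. ∎

### 4.5 Proof of Proposition A

We add much finer noise, which makes the dynamics behave like a Markov chain for a long time. Put

$$N=\lceil e^{\ell^3}\rceil,\qquad n=\lceil N\log^2N\rceil,\qquad r_1\approx e^{-\ell^6},\qquad r\approx e^{-\ell^{10}}.$$

Note that $1/w=N^{o(1)}$. Let $q$ be the sum of levels at all scales in $[r,r_1]$, with strength $r_1$ and uniformly distributed coefficients. Let $q'$ be one more level, of scale $r$ and strength $r_1$. Each of its coefficient vectors is zero with probability $1/2$ and uniform otherwise. Then $\|q\|_{C^2}+\|q'\|_{C^2}\le\varepsilon_2$.

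Let $T$ be the map of $h+p+q$, and let $\tilde f$ be given by Proposition C. Let $F$ be the map of $h+p+q+q'$. Since $\mathcal A_N$ contracts $L^1$, it suffices to show that $\mathbb E\|\mathcal A_N\tilde f\|_1\to0$.

*Step 1. The Markov chain.* Fix $p$ and $q$. Define

$$Pu=\mathbb E_{q'}\,u\circ F,\qquad\psi=(1-\zeta)\sum_{k\ge0}\zeta^kP^k\tilde f,\qquad X=\langle\psi,\tilde f\rangle.$$

Then $|\psi|\le1$ and $\psi-\zeta P\psi=(1-\zeta)\tilde f$. Pairing this identity with $\psi$ gives

$$\mathbb E_{q'}\|\psi\circ F-\psi\|_2^2=2\langle\psi-P\psi,\psi\rangle\le4X/N.\tag{4.3}$$

Let $z$ lie in a fixed compact subset of the exterior, with coordinates $(\theta^\circ,L^\circ)$ for $T$. With probability $1/8$, the three cells of $q'$ nearest to $\theta^\circ$ have zero coefficients, and then $Fz=Tz$.

With probability $1/8$, only the middle one of these cells has nonzero coefficients. Write $Fz=z+2L\mathbf e(\theta)$ and consider the rectangle

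$$|\theta-\theta^\circ|\le cr_1r^2,\qquad|L-L^\circ|\le cr_1r.$$

The second derivative of the support function is at most $1/w$, and $r\ll w$. So for $(\theta,L)$ in this rectangle and $|a_2|\le c$, the solution $a$ of (4.2) lies in the unit ball. By Lemma 1, the law of $(\theta,L)$ dominates a constant multiple of the uniform law on the rectangle.

Let $\tilde\psi(z)$ be the average of $\psi(z+2L\mathbf e(\theta))$ over the rectangle. By (4.3), on every fixed compact subset of the exterior,

$$\|\psi\circ T-\psi\|_2+\|\tilde\psi-\psi\|_2\le C\sqrt{X/N}.$$

The coordinates $\theta^\circ,L^\circ$ are $C/w$-Lipschitz in $z$, and $|\psi|\le1$. Hence $|\nabla\tilde\psi|\le C/(wr_1r^2)\le r^{-3}$.

Apply Proposition C to $\tilde\psi$, using Lemma 3 to telescope $\psi\circ T^m-\psi$. We obtain $X\le w^{-6}(\sqrt{X/N}+1/N)$, and therefore

$$X\le N^{-1+o(1)}.\tag{4.4}$$

*Step 2. Return to the true dynamics.* Freeze $p$ and $q'$. Apply Proposition B(a) to the noise $q$ at distance $10r$, with reference oval $h+p$, $B=N^3$, $W=\emptyset$ and $\nu=1$. Here $\Lambda\le e^{C\ell^9}$, so $\Lambda r\le N^{-2}$.

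The points of $D_1\cup D_2$ that leave $\Omega_B$ within $n$ steps must come within $N^{-3}$ of the reference oval. They have area at most $CnN^{-3}$. Lemma 2, applied to the level $q'$, now gives

$$\big|\mathbb E\langle\tilde f\circ F^k,\tilde f\rangle-\mathbb E\langle P^k\tilde f,\tilde f\rangle\big|\le N^{-3/2}\qquad(k\le n).$$

The function $u=\mathcal A_N\tilde f$ satisfies $u-\zeta u\circ F=(1-\zeta)\tilde f$. Pairing with $u$ gives $\|u\|_2^2\le\langle u,\tilde f\rangle$. Since $\zeta^n\le e^{-\log^2N}$, we conclude from (4.4) that

$$\mathbb E\|\mathcal A_N\tilde f\|_2^2\le N^{-1+o(1)}.$$

*Step 3. From $L^2$ to $L^1$.* Apply Lemma 4 to $h+p$, with $M=w^{-2}$. Far from the table, $H$ is comparable to $|z|$ and is $M^C$-Lipschitz. The perturbation $q+q'$ changes the map there by at most $M^Cr_1$.

Thus, while $|z|\ge N^{1/3}$, two steps of $F$ or of $F^{-1}$ change $H$ by at most $N^{-2/3+o(1)}$. It follows that for $k\le n$ the functions $\tilde f\circ F^k$ are supported in a common disc of radius $N^{1/3+o(1)}$. By the Cauchy–Schwarz inequality,

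$$\mathbb E\|\mathcal A_N\tilde f\|_1\le N^{1/3-1/2+o(1)}+C\zeta^n\to0.\qquad∎$$

## 5. Proof of Proposition C

The proof is a finite time form of Hopf's argument. We first estimate the derivative along a typical orbit. We then construct short segments whose images cross the tangent rays of the sides. Finally, we connect these segments to one another.

### 5.1 Products of random shears

For an orbit $x_0,\dots,x_\tau$ of $T$, write $\theta_k=\theta(x_k)$ and

$$A_k=DT(x_k),\quad A_{j,k}=A_{k-1}\cdots A_j,\quad v_k=A_{0,k}\mathbf e(\theta_0),\quad J_k=\langle v_k,\mathbf n(\theta_k)\rangle.$$

Call the orbit *$\varepsilon$-simple* if its angles are pairwise more than $10\varepsilon$ apart and $\theta_0,\dots,\theta_{\tau-1}\notin W$.

**Lemma 5.** *Let $\varepsilon\in\{\varepsilon_1,\varepsilon_2\}$. Let $\kappa$ be the strength of that level, and put $\mu=\kappa/\ell$. Freeze the other levels, and prescribe either $x_0$ or $x_\tau$ in a fixed compact subset of the exterior. For $0\le j\le k\le\tau$ and $G\ge1$,*

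$$\mathbb P\big(\varepsilon\text{-simple},\ \|A_{j,k}\||v_j|>G|J_k|\big)\le C\mu^{-3}G^{-1/3}+e^{-\ell^2/9}\quad(k\ge3),\tag{5.1}$$

$$\mathbb P\big(\varepsilon\text{-simple},\ \|A_{j,k}\|<e^{c\mu^2(k-j)}\big)\le Ce^{-c\mu^2(k-j)}+e^{-\ell^2/9}.\tag{5.2}$$

*Proof.* By Lemma 2 we may use the resampled process. Condition on all points and angles, and on the two outer cells at each step.

By Lemma 1, the coefficient vector of each middle cell then lies on a line. Its conditional density is proportional to the original density, because the Jacobian is constant on that line. Except with probability $e^{-\ell^2/9}$, all these lines meet the ball $|a|\le1/2$.

By (2.1), $A_k=-S_k(s_k)$, where

$$S_k(s)v=v-s\langle v,\mathbf n(\theta_k)\rangle\mathbf e(\theta_k),\qquad s_k=\text{const}+4\kappa a_2/L(x_k).$$

The $s_k$ are independent and bounded. Each has density at most $C/\mu$, and at least $c/\mu$ on an interval of length $\mu$. Consecutive directions $\mathbf e(\theta_k)$ are uniformly transverse, by Lemma 3.

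For (5.1) we may assume $j\le k-3$, since replacing a larger $j$ by $k-3$ costs only a constant. Regard

$$J_k=\langle A_{j+2,k-1}A_{j+1}A_jv_j,\ A_{k-1}^*\mathbf n(\theta_k)\rangle$$

as a polynomial of degree at most $3$ in $s_j,s_{j+1},s_{k-1}$. Let these variables take the values $0$ and $1$. By transversality, two of the vectors $A_{j+1}A_jv_j$ span an area at least $c|v_j|^2$. The two vectors $A_{k-1}^*\mathbf n(\theta_k)$ span an area at least $c$.

So some coefficient of the polynomial has modulus at least $c\|A_{j,k}\||v_j|$. By the Remez inequality, the set where $|J_k|<\|A_{j,k}\||v_j|/G$ has volume at most $CG^{-1/3}$ in a bounded cube. This proves (5.1).

For (5.2) we use the unitary representation method of Virtser [15] and Goldsheid [6]. Let $U_Au=u\circ A^{-1}$ on $L^2(\mathbb R^2)$, and let $Q_k=\mathbb E\,U_{S_k(s_k)}$. We claim that $\|Q_{k+1}Q_k\|\le1-c\mu^2$.

Suppose $\|u_0\|=1$ and $\|Q_{k+1}Q_ku_0\|^2\ge1-\eta$, and put $u=Q_ku_0$. For any $v$, and independent copies $s,s'$ of $s_i$,

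$$\|v\|^2-\|Q_iv\|^2=\tfrac12\mathbb E\|U_{S_i(s-s')}v-v\|^2.$$

Apply this to $v=u_0$ with $i=k$, and to $v=u$ with $i=k+1$. Since $Q_k$ commutes with $U_{S_k(t)}$, for each $i\in\{k,k+1\}$ there is $t\in[\mu/4,\mu/2]$ with $\|U_{S_i(t)}u-u\|\le C\sqrt\eta$.

For small $c_1$, the two cones $V_i=\{v:|\langle v,\mathbf n(\theta_i)\rangle|\ge c_1|v|\}$ cover the plane. Let $t'$ be the first multiple of $t$ exceeding $2/c_1$. The three cones $V_i$ and $S_i(\pm t')V_i$ meet only at the origin. Hence

$$\int_{V_i}|u|^2\le\tfrac13\|u\|^2+C\sqrt\eta/\mu.$$

Adding these two inequalities gives $\eta\ge c\mu^2$, which proves the claim.

For the unit disc $D$ we have $\langle U_A1_D,1_D\rangle\ge c/\|A\|$. Therefore $\mathbb E\|A_{j,k}\|^{-1}\le Ce^{-2c\mu^2(k-j)}$, and Markov's inequality gives (5.2). ∎

### 5.2 Segments that reach the sides

Suppose $\theta_0,\dots,\theta_{\tau-1}\notin W$. Let $T_k$ be the map of $h^i+p+q$, where $\theta_k$ lies in the gap following $W_i$. It agrees with $T$ at all points whose angle lies in that gap. By (2.1), on fixed compact sets,

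$$\|DT_k(x)-A_k\|\le\varpi(|x-x_k|),\qquad\varpi(d)=C\Big(\frac d{\varepsilon_1}+\min\Big(\ell^{-78},\frac d{\varepsilon_2}\Big)+\varepsilon_2\Big).$$

The first term accounts for $h^i$ and the scales at least $\varepsilon_1$, the second for the finer scales of $p$, and the third for $q$. Put $x_k(t)=T_{k-1}\cdots T_0(x_0+tv_0)$.

**Lemma 6.** *Suppose that $\|A_{j,k}\||v_j|\le G_j|J_k|$ for all $j\le k\le\tau$ with $k\ge3$. Suppose also that*

$$\sum_{j=0}^\tau G_j\,\varpi(2t_0|v_j|)=o(1).\tag{5.3}$$

*Then $|x_k'(t)|\le2|v_k|\le1/t_0$ for $|t|\le t_0$. For $k\ge3$, the derivative of $\theta(x_k(t))$ lies between $1/2$ and $2$ times $J_k/L(x_k)$.*

*Proof.* We have

$$x_k'(t)-v_k=\sum_{j<k}A_{j+1,k}\big(DT_j(x_j(t))-A_j\big)x_j'(t).$$

Assume $|x_j'|\le2|v_j|$ for $j<k$. Then the right side is $o(|J_k|)$ for $k\ge3$, and $o(|v_k|)$ for $k\le2$. This closes the induction.

Condition (5.3) also gives $t_0|v_k|G_k=o(1)$, and $|v_k|\le G_k|J_k|$ for $k\ge3$. So the change of $\mathbf n$ along the curve contributes only $o(|J_k|)$ to the formula (2.1) for $d\theta$. ∎

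The $i$-th *incoming wedge* is $\{\theta\in W_i\}$, and the $i$-th *outgoing wedge* is its image $\{\theta^-\in W_i\}$. The *position* of a point in either wedge is $u(z)=|\langle z-\gamma(\vartheta_i),\mathbf e(\vartheta_i)\rangle|$. On the two sides of the incoming wedge,

$$u(Tz)-u(z)=\begin{cases}0,&\theta(z)=\vartheta_i,\\2\sigma+O(w),&\theta(z)=\vartheta_i+w.\end{cases}\tag{5.4}$$

**Definition.** A point $x$ is an *entry* of the $i$-th wedge at position $u$ if there are $k\le\tau$, $t_0\le\lambda$ and a subinterval of $[-t_0,t_0]$ on which the curve $t\mapsto T^k(x+t\mathbf e(\theta(x)))$

- has speed at most $1/t_0$,
- joins the two sides of the incoming wedge inside it, and
- has all its positions within $\sigma/100$ of $u$.

We call this curve the *arc* of $x$. An *exit* is the mirror notion, defined with $T^{-k}$, $\theta^-$ and the outgoing wedge.

**Lemma 7.** *Let $x$ be uniform in $D_1$ or in $D_2$. With probability $1-o(1)$ in $(p,x)$, it is an entry of some wedge, at a position in a fixed compact subset of $(0,\infty)$.*

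*Proof.* Take $x_0=x$. By area preservation, the probability that some $\theta_k$ lies within $\delta^2$ of $W$ is $O(\tau\delta)$. We exclude this event.

Since $\sigma\ll\delta\ll\varepsilon_1$, the table $h+p+q$ is itself tame for $r=10\varepsilon_1$ and $B=\ell$. So Proposition B(a) applies with $\nu=1$, no exceptional set of angles, and $\Lambda\le e^{C(\log\ell)^3}$. Thus the orbit is $\varepsilon_1$-simple with probability $1-o(1)$.

Apply Lemma 5 with $\mu=\ell^{-2}$. With probability $1-o(1)$, the first hypothesis of Lemma 6 holds with

$$G_j=\ell^{63}\quad(j\ge\tau-\ell^7),\qquad G_j=1/\delta\quad(j<\tau-\ell^7),$$

and $\|A_{j,\tau}\|\ge e^{c\ell^{-4}(\tau-j)}$ for all $j<\tau-\ell^7$. Indeed, the first range of $j$ contributes a failure probability $O(\ell^{14}\ell^6\ell^{-21})$, and the other contributions are smaller.

Let $t_0=C\delta/|J_\tau|$ with $C$ large. Then $t_0|v_j|\le C\delta G_j/\|A_{j,\tau}\|$. The terms of (5.3) with $j\ge\tau-\ell^7$ sum to $O(\ell^{7+63-78})$. For the other terms $t_0|v_j|\le\varepsilon_2^2$, so they sum to $O(\tau\varepsilon_2/\delta)$. Hence Lemma 6 applies. Taking $j=0$ also gives $t_0\le\lambda$.

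Put $t_k=t_0(1-k/(2\tau))$. Let $k$ be the first time at which $\theta(x_k([0,t_k]))$ meets $W$. This time exists, because for $k=\tau$ that set is an interval of length at least $2\delta$. Also $k\ge3$, since $t_0\le\lambda$.

On $[0,t_{k-1}]$ all earlier curves stay in their gaps, so there $x_k(t)=T^k(x+tv_0)$. The angle of $x_k(t)$ travels at least $\delta^2$ before it reaches $W$. By Lemma 6, it travels a further $\delta^2/(8\tau)>w$ on $[t_k,t_{k-1}]$. Thus the curve crosses a wedge completely. The crossing arc has length $O(G_kw)=o(\sigma)$, and its position is controlled by Lemma 3. ∎

A *site* is the part of a wedge where $u\in[j\sigma/10,(j+1)\sigma/10]$, for an integer $j$. We only use sites with positions in a fixed compact subset of $(0,\infty)$.

**Lemma 8.** *Let $z$ be uniform in a given incoming site. With probability $1-O(\delta^4)$, the point $T^{-\tau}z$ is an entry of that wedge at position $u(z)$. The mirror statement holds for outgoing sites.*

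*Proof.* Take $x_\tau=z$. Suppose some angle of the backward orbit comes within $10\varepsilon_2$ of $\Theta$ or of an angle already met, and stop at the first such time. The resulting path is covered by the mirror version of Proposition B(b).

We use $r=10\varepsilon_2$, $B=\ell$, $I=W_i$ and the $\nu=2\pi/\delta$ tables $h^{i'}+q$. Then $\Lambda\le e^{C\ell\log\ell}$. The site has area comparable to $w\sigma$. So the probability of such a return is at most

$$\frac{C\tau\Lambda\,\varepsilon_2^{1+1/(C\log\ell)}}{w\sigma}\le\exp\Big(C\ell\log\ell-\frac{\ell^2}{C\log\ell}\Big)=o(\delta^4).$$

Freeze all levels but the one of scale $\varepsilon_2$. That level moves angles by $O(\varepsilon_2^2)\ll w$ and positions by $O(\varepsilon_2)\ll\sigma$. So the joint law of this level and $z$ is dominated by a constant times a product probability, and Lemma 5 applies with $\mu=\ell^{-81}$.

With probability $1-O(\delta^4)$, the first hypothesis of Lemma 6 holds with all $G_j=\delta^{-15}$, and $\|A_{0,\tau}\|\ge e^{c\ell^{38}}$.

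Let $t_0=Cw/|J_\tau|$ with $C$ large. Then $t_0\le\lambda$ and $t_0|v_j|\le C\delta^{35}\varepsilon_2$. The sum in (5.3) is $O(\tau\delta^{20})$, and the curves $x_k(t)$ avoid the incoming wedges for $k<\tau$. By Lemma 6, $x_\tau(t)$ crosses the wedge along an arc of length $o(\sigma)$ through $z$. ∎

### 5.3 Linking entries and exits

An entry $x$ and an exit $y$ are *linked* if the image of the arc of $x$ under $T$ or $T^2$ meets the arc of $y$. There are two sources of links.

1. *Along a wedge.* By (5.4), the image of an entry arc at position $u$ runs inside the outgoing wedge from position about $u$ to position about $u+2\sigma$. An exit arc separates this wedge. So the entry is linked to every exit of the same wedge with position in $[u+\sigma/2,u+3\sigma/2]$.

2. *Between wedges.* Suppose $\vartheta_{i'}-\vartheta_i\in[\pi/3,2\pi/3]$. The $i$-th outgoing wedge crosses the $i'$-th incoming wedge transversally, at positions in a fixed compact subset of $(0,\infty)$. Both wedges have width $O(w)$ there. Take an entry of wedge $i$ whose image arc extends $\sigma/2$ past the crossing on both sides. Take an exit of wedge $i'$ whose preimage arc does the same. These two curves meet, so the entry and the exit are linked.

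Choose a compact interval of positions containing in its interior these crossings and the positions of Lemma 7. In each wedge take the incoming sites whose indices $j$ correspond to this interval, and the outgoing sites with indices $j+10$. There are $O(\delta^{-3})$ sites.

Given the table, choose independent uniform points $x\in D_1$, $y\in D_2$, and one in each site. Move the incoming site points by $T^{-\tau}$ and the outgoing ones by $T^\tau$. Each of the resulting *marked points* has density at most $C/(w\sigma)$. By Lemma 3, we can choose a fixed compact set $\Omega$ containing a fixed neighbourhood of all possible marked points.

Let $\mathcal S$ be the event that the conclusions of Lemmas 7 and 8 hold for all marked points. Its probability is $1-o(1)$.

On $\mathcal S$ the graph of links is connected. Indeed, the entry of site $j$ is linked to the exits of sites $j+9$ and $j+10$, which connects each wedge. Links of the second kind connect different wedges. Finally, $x$ and $y$ are each linked to an exit.

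For a fixed table, define

$$\tilde f(z)=1_{D_1}(z)\,\mathbb P(\mathcal S\mid x=z)-1_{D_2}(z)\,\mathbb P(\mathcal S\mid y=z).$$

Then $\mathbb E_p\|f-\tilde f\|_1=o(1)$ and $\int\tilde f\psi=|D_1|\,\mathbb E[(\psi(x)-\psi(y))1_{\mathcal S}]$. On $\mathcal S$ we bound $|\psi(x)-\psi(y)|$ by the sum over all linked pairs of marked points. This gives

$$\Big|\int\tilde f\psi\Big|\le\frac{C\delta^{-6}}{(w\sigma)^2}\iint_{\mathcal L}|\psi(x)-\psi(y)|\,dx\,dy,\tag{5.5}$$

where $\mathcal L$ is the set of possible linked pairs of marked points.

Let $(x,y)\in\mathcal L$, and put $\mathbf e=\mathbf e(\theta(x))$ and $\mathbf e'=\mathbf e(\theta^-(y))$. There are $m\le2\tau+2$ and $|t|,|t'|\le\lambda$ such that $z=x+t\mathbf e$ satisfies $T^mz=y+t'\mathbf e'$. In particular,

$$|\psi(x)-\psi(y)|\le|\psi(T^mz)-\psi(z)|+2\lambda\sup_\Omega|\nabla\psi|.\tag{5.6}$$

Consider the map $\Phi_m(z)=(\theta(z),\theta^-(T^mz))$. By (2.1), its Jacobian $\mathcal J$ is comparable to $|DT^m(z)\mathbf e\wedge\mathbf e'|$. Since $T$ preserves area, we may evaluate this exterior product at the point where the arcs meet. The speed bounds for the arcs and $\|DT\|\le C/w$ give

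$$|tt'|\,\mathcal J(z)\le Cw^{-2}.$$

The pairs $(t,t')\in[-1,1]^2$ satisfying this inequality have area at most $Cw^{-2}(1+\log^+\mathcal J)/\mathcal J$. Moreover $\log^+\mathcal J\le C\tau\log(1/w)$.

Now write $x$ and $y$ in their coordinates of angle and tangent length. Their two angles are $\Phi_m(z)$, and their tangent lengths are determined by $z,t,t'$. By the area formula for $\Phi_m$, the first term of (5.6) has integral over $\mathcal L$ at most

$$Cw^{-2}\tau\log(1/w)\sum_{m\le2\tau+2}\int_{\Omega\cap T^{-m}\Omega}|\psi\circ T^m-\psi|.$$

Insert this in (5.5). The powers of $\delta^{-1}$ and $\ell$ are together less than $1/w$, and Proposition C follows. ∎

## 6. Conclusion and further open questions

For the semi-disc, stable and escaping motions coexist [2, 10]. For a generic convex table both have zero measure, and the typical orbit oscillates between the table and infinity.

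Our perturbation keeps the curvature bounded above. It does, however, lower the curvature almost to zero on many short arcs, so the proof does not reach the $C^2$ topology.

**Question 1.** Is the outer billiard around a generic $C^2$ curve of positive curvature ergodic? What is the highest regularity of an ergodic table?

The argument also gives no explicit table.

**Question 2.** Is there a piecewise smooth table for which almost every orbit is unbounded?

## Appendix A. Proof of Proposition B

Perturbing an orbit at a point isolated from its other points is a familiar idea; see Kaloshin and Hunt [9]. Here we combine it with an induction that shortens the path by a fixed factor.

A *coincidence at scale $s$* is a pair $i<j$ with $|\theta_i-\theta_j|\le s$. We call $i$ and $j$ *partners*. If $s\le2r_0$, then (4.1) forces $j-i\ge3$.

We prove the estimates for slightly more general paths. The $k$-th line is now tangent to its own table $\hat h_k+p$, for a prescribed sequence $\hat h_k\in\{h,h^1,\dots,h^\nu\}$. For $1\le k\le m-1$ we require $\theta_k\notin W$ only when $\hat h_k=h$. All bounds are uniform in the sequence. The measure $\mathfrak m$ can be computed at any vertex, and the setting is mirror symmetric.

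At the cost of a factor $\nu^C$, we may assume that any bounded number of the interior tables are tame. When a cell of scale $\varepsilon\ge r$ is changed, a bounded number of tame reflections move vertices and angles by at most $B^C\varepsilon$. The new path then lies in $\Omega_{B+1}$. We enlarge the domain in this way $O(\log n)$ times. This changes $B$ by a bounded factor, which we suppress.

### A.1 Spreading by one or two reflections

**Lemma 9.** *Fix $z_j$ and all coefficients except those of the cells named below, which have scale $\varepsilon$. Consider only paths in $\Omega_B$.*

*(i) Let $I$ be an interval of length at most $2r_0$. The probability that $\theta_j$ lies in the core of a given cell and $\theta_{j+1}\in I$ is at most $Z^C|I|/\varepsilon$.*

*(ii) Let $Y_\theta$ be a measurable family of sets of area at most $A$. The probability that $\theta_j,\theta_{j+1}$ lie in the cores of two given cells and $z_{j+2}\in Y_{\theta_j}$ is at most $Z^CA/\varepsilon^2$.*

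*Proof.* By Lemma 1, $(\theta_j,L_j)$ has density at most $Z^C\varepsilon^{-3}$, and $\theta_j$ ranges over an interval of length $CB\varepsilon^2$.

In (i), the angle $\theta_{j+1}$ lies outside the cell, by (4.1). So $z_{j+1}=z_j+2L_j\mathbf e(\theta_j)$ must lie within $CB|I|$ of a fixed line, which meets $\mathbf e(\theta_j)$ at an angle at least $c/B$. This confines $L_j$ to an interval of length $B^C|I|$, and proves (i).

In (ii), apply Lemma 1 twice. The variables $(\theta_j,L_j,\theta_{j+1},L_{j+1})$ have density at most $Z^C\varepsilon^{-6}$. Replace $(L_j,L_{j+1})$ by $z_{j+2}$; the Jacobian is $4\sin(\theta_{j+1}-\theta_j)\ge c/B$. For fixed $z_{j+2}$, the angle $\theta_{j+1}=\theta^-(z_{j+2})$ also ranges over an interval of length $CB\varepsilon^2$. Integration proves (ii). ∎

### A.2 Extending a pattern of coincidences

For $\mathsf A,\mathsf B\subset\{0,\dots,m\}$, let $X(\mathsf A,\mathsf B;s)$ be the set of paths in which every index of $\mathsf A$ has an earlier partner at scale $s$, and every index of $\mathsf B$ has a later one. For $s\ge r_0$ we impose no condition.

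**Lemma 10.** *Let $r\le s<r_0$, let $j\ge1$, and let $m-j$ be bounded. If $j+1\in\mathsf A$ and $E$ is a condition on $\theta_0,\dots,\theta_{j-1}$, then*

$$\mathfrak m\big(E\cap X(\mathsf A,\mathsf B;s)\big)\le Z^C\sup_{\varepsilon\ge s}\frac s\varepsilon\,\mathfrak m\big(E\cap X(\mathsf A\cup\{j\},\mathsf B;B^C\varepsilon)\big).\tag{A.1}$$

*If $j+2,j+3\in\mathsf A$, then*

$$\mathfrak m\big(X(\mathsf A,\mathsf B;s)\big)\le Z^C\sup_{\varepsilon\ge s}\ \max_{j'\in\{j,j+1\}}\frac{s^2}{\varepsilon^2}\,\mathfrak m\big(X(\mathsf A\cup\{j'\},\mathsf B;B^C\varepsilon)\big).\tag{A.2}$$

*The suprema include the choice of the sequence of tables.*

*Proof.* Make the tables $j,\dots,m-1$ tame. For (A.1), let $d$ be the distance from $\theta_j$ to the earlier angles. Paths with $d\le10s$ are already counted on the right.

Otherwise, let $\varepsilon\ge s$ be the largest scale not exceeding $\min(d/4,r_0)$. Take the cell of that scale whose centre is nearest to $\theta_j$. It contains no earlier angle. We sum over the possible scales and cells.

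Fix a cell, the vertex $z_1$ and all other coefficients. Suppose that the event occurs, with this choice of cell, for some value of its coefficients. Then $\theta_0,\dots,\theta_{j-1}$ and $z_j$ are the same for all values. The partner of $j+1$ is among these fixed angles. By Lemma 9(i), the event has conditional probability at most $Z^Cs/\varepsilon$.

On the other hand, every value of the coefficients moves the angles by at most $B^C\varepsilon$. Also $d\le8\varepsilon$ unless $\varepsilon=r_0$. So for every value the path belongs to the event on the right of (A.1), with $\theta_j$ within $B^C\varepsilon$ of the cell. Each path is counted for at most $B^C$ cells of a given scale. This proves (A.1).

For (A.2), let $d$ be the distance from $\{\theta_j,\theta_{j+1}\}$ to $\{\theta_0,\dots,\theta_{j-1}\}$, and use two cells in the same way. The partners of $j+2$ and $j+3$ lie in $\{0,\dots,j\}$. Once $\theta_j$ is given, their angles are fixed, and so are the values of $p$ at these angles, by (4.2).

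For each choice of partners, the lines $j+2$ and $j+3$ are therefore determined up to $Cs$. Hence $z_{j+3}$ lies in a set of area $Z^Cs^2$ that depends only on $\theta_j$. The reflection $j+2$ involves neither cell and preserves area, so the same is true of $z_{j+2}$. Apply Lemma 9(ii) and conclude as before. ∎

### A.3 The induction

Say that a family of events has *exponent $\beta\in[1,2]$ with constant $\Lambda'$* if its measure is at most $\Lambda's^\beta$ for all $s\ge r$. We always take $\Lambda'\ge Z^C$, so that the bound is automatic for $s\ge r_0/2$. Call a path *closed* at scale $s$ if its last four indices have earlier partners and its first four have later partners.

*Step 1. Reduction to closed paths.* Suppose closed paths of length at most $m$ have exponent $\beta>1$ with constant $\Lambda'$. We claim that, for paths of length at most $m$ and with constant $Z^C\Lambda'$,

- having one coincidence has exponent $1$;
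- having two coincidences has an exponent $\beta'>1$ with $\frac1{\beta'-1}\le\frac1{\beta-1}+C$.

Patterns with an index at most $2$ in $\mathsf A$ are empty for $s<r_0$. They have exponent $2$, and we stop whenever such a pattern or its mirror image appears. Choices of indices and subpaths cost a factor $n^C$.

For one coincidence, cut the path at its later end. Apply (A.1) three times, so that $\mathsf A$ contains the last four indices. Choose their partners, start the path at the earliest one, and apply the mirror of (A.1) three times. The result is a closed path. Each application preserves exponent $1$, which proves the first claim.

Two coincidences give two distinct indices with earlier partners, at scale $2s$. Let $\mathsf A$ consist of these indices, and cut the path at the later one. Let $j$ be the largest index not in $\mathsf A$.

If $\mathsf A$ has an element below $j$, apply (A.1), with $E$ the existence of a coincidence at scale $s$ before $j$. By the first claim, $E$ has exponent $1$. Moreover

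$$\frac s\varepsilon\min(s,\varepsilon^\beta)\le s^{2-1/\beta}.$$

So exponent $\beta$ for the new pattern gives exponent $2-1/\beta$ for the old one. This increases $1/(\beta-1)$ by $1$. The constant is at most $Z^C$ times the larger of the two constants involved.

If $\mathsf A$ has no element below $j$, then $j+1,j+2\in\mathsf A$. Apply (A.2) at $j-1$, which loses nothing in the exponent.

After a bounded number of these moves, $\mathsf A$ contains the last four indices. Consecutive indices cannot share a partner, so these four have at least two distinct partners. Start the path at the earliest of them, and repeat the procedure in mirror form. We again reach a closed path, which proves the second claim.

*Step 2. Short paths.* For $m\le1000$, continue the forward moves of Step 1 until $\mathsf A$ contains an index at most $2$. With constant $Z^C$, this gives exponent $1$ for one coincidence, and then exponent $1+1/C$ for two. Closed paths have two coincidences, so this starts the induction.

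*Step 3. Cutting a closed path in the middle.* Let $m>1000$. Suppose that two coincidences in paths of length at most $0.8m$ have exponent $\beta$ with constant $\Lambda'$. We show that closed paths of length $m$ have exponent $\beta$ with constant $Z^C\Lambda'$.

If two of the last four indices have partners at least $m/4$, the hypothesis applies to a subpath. Otherwise two consecutive ones have partners below $m/4$. Likewise we may assume that two consecutive indices among the first four have partners above $3m/4$.

Put $k=\lfloor m/2\rfloor$ and make the tables $k,\dots,k+5$ tame. For $j\in\{k,k+2,k+4\}$, consider the distance from $\{\theta_j,\theta_{j+1}\}$ to all other angles. Choose $j$ for which this distance $d$ is largest.

Each of the three pairs contains an index with a partner at scale $d$. For two of these indices, the partners are both earlier or both later. Thus one of the subpaths $[0,k+5]$ and $[k,m]$ has two coincidences at scale $d$. If $d\le10s$, we are done.

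Otherwise choose $\varepsilon$ and two cells around $\theta_j,\theta_{j+1}$ as in Lemma 10. These cells contain no other angle of the path. Let $p^\circ$ be obtained from $p$ by replacing their coefficients with independent copies. Put $z^-=z_j$ and $z^+=z_{j+2}$.

Consider the $p^\circ$-path on $[0,k+5]$ through $z^-$, and the $p^\circ$-path on $[k,m]$ through $z^+$. They agree with the original path before $j$ and after $j+1$, respectively. They are $B^C\varepsilon$-close to it elsewhere. Hence:

1. one of them has two coincidences at scale $B^C\varepsilon$, unless $\varepsilon=r_0$;
2. each has two consecutive angles within $s$ of angles of the other.

Given $p^\circ$ and $z^-$, the point $z^+$ has density at most $Z^C\varepsilon^{-2}$ on our event, by Lemma 9(ii). Only $B^C$ pairs of cells are close enough to the angles $j,j+1$ of the first path to contribute. So the contribution of the scale $\varepsilon$ is at most

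$$Z^C\varepsilon^{-2}\,\mathbb E_{p^\circ}\iint 1_{\{\text{conditions 1 and 2}\}}\,dz^-\,dz^+.$$

Fix the path that has two coincidences, and integrate first over the other one. By condition 2 and (4.1), one of its vertices lies in a fixed set of area $Z^Cs^2$. Since reflections preserve area, the contribution is at most

$$Z^C\varepsilon^{-2}s^2\Lambda'\varepsilon^\beta\le Z^C\Lambda's^\beta.$$

The same bound holds for $\varepsilon=r_0$, where we use the total measure of paths. Summing over the scales completes this step.

*Step 4. Conclusion.* Alternate Steps 1 and 3, $O(\log n)$ times. For paths of length at most $n$, with constant $\Lambda=Z^{C\log n}$, one coincidence has exponent $1$ and two coincidences have exponent $\beta=1+1/(C\log n)$. This proves (a).

For (b), let $E=\{\theta_0\in I\}$, so that $\mathfrak m(E)\le CB^2r$. If $m=1$, both angles of $z_1$ are constrained, and the measure is at most $Z^Cr^2$.

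For $m\ge2$, the proof of (A.1) is unchanged if the points of $\Theta$ are also allowed as partners of $m$. Apply it at $j=m-1$. Then apply it at $j=m-2$, unless the pattern is already empty below the scale $r_0$. The resulting paths have two coincidences. So the measure in (b) is at most

$$Z^C\sup_{\varepsilon\ge r}\frac r\varepsilon\min(r,\Lambda\varepsilon^\beta)\le Z^C\Lambda\,r^{2-1/\beta}.$$

After enlarging the constants, this is (b). ∎
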